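\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title{Rigidity of Critical Circle Maps from the Real Bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short real-variable proof that $C^3$ critical circle maps sharing a bounded type rotation number and a criticality are $C^{1+\alpha}$ conjugate. The only results quoted are Yoccoz's topological classification and the real bounds. The criticality need not be an integer.
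\end{abstract}

\maketitle

\section{Introduction}

A topological conjugacy between two circle maps without periodic orbits is often forced to be smooth. For diffeomorphisms with Diophantine rotation number this is the theory of Herman \cite{H79}, which can now be obtained from elementary cross-ratio estimates \cite{KT09}. When a critical point is present, the known proofs rely on holomorphic dynamics. In this article we show that, for bounded combinatorics, cross-ratios are again enough.

Let $\T=\R/\Z$ and $P(z)=z|z|^{d-1}$, where $d\geq3$ is real. A \emph{critical circle map of criticality $d$} is an orientation-preserving $C^3$ homeomorphism $f$ of $\T$ with a single critical point, near which it equals a constant plus $P\circ\phi$, for a $C^3$ local diffeomorphism $\phi$ vanishing at that point. An irrational number has \emph{type bounded by $M$} if its partial quotients are at most $M$.

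The rigidity of these maps was conjectured in the eighties. De Faria and de Melo reduced it to the exponential convergence of renormalization \cite{dFdM1}, and proved that convergence for real-analytic maps of bounded type, using complex bounds and McMullen's theory of towers \cite{dFdM2}. Yampolsky \cite{Ya} and Khanin and Teplinsky \cite{KT07} treated real-analytic maps of unbounded type. The smooth case was settled in \cite{GdM}:

\begin{maintheorem}[Guarino--de Melo]\label{old}
If two $C^3$ critical circle maps have equal odd criticalities and a common rotation number of bounded type, then they are $C^{1+\alpha}$ conjugate, with a universal exponent $\alpha>0$.
\end{maintheorem}

Their proof shadows the renormalizations of a smooth map by real-analytic commuting pairs, built with asymptotically holomorphic extensions and the Ahlfors--Bers theorem, and then invokes the analytic theory. The extension to $C^4$ maps of arbitrary type in \cite{GMdM} rests on the same shadowing. For criticalities close to odd integers, Gorbovickis and Yampolsky \cite{GY} obtained rigidity results by perturbing the analytic theory. We prove the following.

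\begin{maintheorem}[Main result]\label{main}
For every real $d\geq3$ and every $M\geq1$ there is $\alpha=\alpha(d,M)>0$ with the following property. If $f$ and $g$ are $C^3$ critical circle maps of criticality $d$ with a common irrational rotation number of type bounded by $M$, then a $C^{1+\alpha}$ circle diffeomorphism conjugates $f$ to $g$.
\end{maintheorem}

For odd $d$ this is Theorem \ref{old}. The word \emph{universal} has to mean ``depending only on $d$ and $M$''. The rate obtained in \cite{GdM} depends on $M$, through the Lipschitz constant of renormalization, and we show in Appendix \ref{app} that no exponent works for all $M$. As far as we know, Theorem \ref{main} is new for general real $d$. Its proof uses no renormalization operator, no complex extension and no previous rigidity theorem.

Here is an informal description of the argument. Let $h$ be the topological conjugacy between $f$ and $g$, and consider the relative entropy of the M\"obius-invariant measure $\omega=dx\,dx'/(x-x')^2$ with respect to $h^*\omega$. We call the part of it that lies between two combinatorial scales the \emph{energy} of $h$. Since $g\circ h\circ f^{-1}=h$, one step of the dynamics cannot change the energy. Away from the critical point the maps are almost M\"obius at small scales, and nothing is gained or lost. At the critical point, however, $h$ is replaced by $P\circ h\circ P^{-1}$, and an explicit computation shows that this \emph{increases} the energy, at every scale, by the square of the distortion of $h$ at that scale. The total gain must be balanced by boundary terms at the two extreme scales. So the tail of a positive series is bounded by a multiple of its first term, and the series converges geometrically.

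Several ingredients are classical. The measure $\omega$ is the Liouville current \cite{Bo}, and the quadratic part of the relative entropy is a multiple of the Weil--Petersson norm \cite{NV}; see \cite{LTW} for a related M\"obius-invariant action. Transporting cross-ratios along disjoint intervals goes back to \cite{Yo,Sw}, and Section \ref{first} and Lemma \ref{spread} play the role of the smoothness criterion of \cite{dFdM1}. The Fourier argument in Section \ref{power} is in the manner of Schoenberg \cite{Sc}, and the passage to geometric decay is Widman's hole-filling \cite{Wi}. What we believe to be new is the monotonicity of the energy under power maps, and its use to prove rigidity.

In Section \ref{first} we reduce Theorem \ref{main} to the decay of ratio distortion (Theorem \ref{decay}), and in Section \ref{second} we reduce this to an $L^2$ estimate at the critical point (Theorem \ref{Ltwo}). Section \ref{energy} defines the energy, Section \ref{power} proves its monotonicity, and Section \ref{final} combines the two to prove Theorem \ref{Ltwo}. The appendix is not needed for the proof.

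\section{A first reduction}\label{first}

Fix $f$ and $g$ as in Theorem \ref{main}, with rotation number $\rho$. The critical point differs from the critical value, so we may choose charts near these two points independently. After $C^3$ changes of coordinates we therefore have
\[
f(z)=f(0)+P(z),\qquad g(z)=g(0)+P(z)\qquad\text{near }0 .
\]

A constant is \emph{universal} if it depends only on $d$ and $M$. The letters $c,C$ and the symbols $\lesssim$, $\asymp$ refer to positive universal constants; further dependence is displayed, as in $C(p)$. Constants written $C_*$, and the threshold in the phrase ``for large $n$'', may also depend on $f$ and $g$. Derivatives are denoted by $D$.

\subsection{Real bounds}
Let $q_n$ be the denominators of the convergents of $\rho$, and let $I_n$ be the closest return interval between $0$ and $f^{q_n}(0)$. The arcs $f^i(I_n)$, $0\le i<q_{n+1}$, and $f^i(I_{n+1})$, $0\leq i<q_n$, form the dynamical partition $\mathcal P_n$. We quote the following.

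\begin{theorem}\label{rb}
A critical circle map $f$ of criticality $d$ with irrational rotation number is topologically conjugate to a rotation. There is $K_0=K_0(d)>1$ such that, for all $n\geq n_0(f)$, the ratio of the lengths of two adjacent atoms of $\mathcal P_n$ is at most $K_0$.
\end{theorem}

The first assertion is due to Yoccoz \cite{Yo}, and the second to Herman and \'Swi\c{a}tek \cite{H88,Sw}. For this form, with real $d$ and with $K_0$ independent of $f$, see \cite[Theorem A]{EdFG}.

Let $x,y:\T\to\T$ be the orientation-preserving homeomorphisms with
\[
x(0)=y(0)=0,\qquad x(\theta+\rho)=f(x(\theta)),\qquad y(\theta+\rho)=g(y(\theta)).
\]
We must show that $h=y\circ x^{-1}$ is smooth. From now on arcs lie in the $\theta$-circle and have length at most $1/2$, and $\dist(J)$ is the distance from the arc $J$ to $0$.

Since $\rho$ has bounded type, $q_{n+1}\asymp q_n$ and the atoms of $x^{-1}(\mathcal P_n)$ have length $\asymp1/q_n$. Moreover:
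\begin{equation}\label{arith}
\begin{gathered}
\text{the distance from $i\rho$ to $\Z$ is at least $c/i$ for all $i\geq1$, and}\\
\text{every orbit of the rotation visits any arc $J$ with gaps at most $C/|J|$.}
\end{gathered}
\end{equation}
Given two short adjacent arcs of equal length, there is $n$ such that each contains an atom of $x^{-1}(\mathcal P_n)$ and their union meets at most $C$ atoms. By Theorem \ref{rb} their images under $x$ have comparable lengths. Repeated bisection gives a universal $\gamma\in(0,1)$ and some $t_0=t_0(f,g)>0$ such that
\begin{equation}\label{qs}
\left(\frac{|J'|}{|J|}\right)^{1/\gamma}\lesssim\frac{|x(J')|}{|x(J)|}\lesssim\left(\frac{|J'|}{|J|}\right)^{\gamma}\qquad\text{if }J'\subset J,\ |J|\leq 8t_0,
\end{equation}
and likewise for $y$. Put $U=[-t_0,t_0]$, taking $t_0$ so small that $f$ and $g$ are exact powers on neighbourhoods of $x(U)$ and $y(U)$.

\subsection{Ratio distortion}
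For a pair $(\theta,\theta')$ of nearby points we write $x=x(\theta)$, $x'=x(\theta')$, and similarly for other functions. If $J$ is the arc between the two points, let
\[
L(J)=L(\theta,\theta')=\log\frac{y-y'}{x-x'}.
\]
Put $\beta=\gamma/5$ and $\eps_0=1$, and for $n\geq1$ define
\begin{gather*}
\eps_n=\sup\big\{|L(J)-L(J')|:\ J'\subset J,\ \ 2^{-n-2}\leq|J'|\leq|J|\leq2^{-n}\big\},\\
\eta_n=\sup_{j\geq0}\,2^{-\beta|n-j|}\eps_j .
\end{gather*}
Both sequences are bounded, by \eqref{qs}. Note that $\eta_n\geq2^{-\beta n}$ and $\eta_j\leq2^{\beta|n-j|}\eta_n$. Joining two nested arcs by a chain of arcs of dyadic lengths, we get for $t=2^{-n}$ and $\Lambda\geq1$:
\begin{equation}\label{chain}
|L(J)-L(J')|\lesssim\Lambda^\beta\eta_n\qquad\text{if }J'\subset J\text{ and }|J|,|J'|\in[t/\Lambda,\Lambda t].
\end{equation}

\begin{maintheorem}\label{decay}
There is a universal $\sigma>0$ such that $\eps_n\leq C_*2^{-\sigma n}$ for all $n$.
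\end{maintheorem}

\begin{proof}[Proof that Theorem \ref{decay} implies Theorem \ref{main}]
The same chain gives $|L(J)-L(J')|\leq C_*|J|^\sigma$ for all $J'\subset J$. Hence $L(J)$ has a finite limit when $J$ shrinks to a point $\theta\in J$. So $h$ is differentiable, and $|L(J)-\log Dh(x(\theta))|\leq C_*|J|^\sigma$ for all $\theta\in J$. Since $|J|\leq C_*|x(J)|^\gamma$ by \eqref{qs}, the function $\log Dh$ is H\"older with exponent $\alpha=\gamma\sigma$.
\end{proof}

\subsection{Logarithmic coordinates}
On $U\setminus\{0\}$, and for pairs of points in this set, let
\[
s=\log|x|,\qquad u=\log\frac yx=L(0,\theta),\qquad r=\log\frac{|x|}{|x'|},\qquad R=\log\frac{|y|}{|y'|}.
\]
Thus $R-r=u-u'$. We write $ds$ for the positive measure $dx/|x|$. A pair is \emph{one-sided} if $\theta\theta'>0$, in which case $r$ and $R$ have the same sign, and \emph{two-sided} if $\theta\theta'<0$. For $a>0$ put
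\[
\Psi_a(r)=\log|\sinh ar|\ \text{ (one-sided pairs)},\qquad \Psi_a(r)=\log\cosh ar\ \text{ (two-sided pairs)}.
\]
A tilde denotes translation by $\rho$: $\wt x=f(x)$, $\wt y=g(y)$ and $\wt L(\theta,\theta')=L(\theta+\rho,\theta'+\rho)$. On $U$ we have $x=\pm e^{s}$ and $\wt x=f(0)\pm e^{ds}$, where the exponent is $d$ times $s$. Therefore
\begin{equation}\label{La}
a(u+u')+\Psi_a(R)-\Psi_a(r)\quad\text{equals $L$ for $a=\tfrac12$, and equals $\wt L$ for $a=\tfrac d2$.}
\end{equation}
On arcs that avoid the critical point define
\[
S_f(z,z')=\log\frac{f(z)-f(z')}{z-z'}-\frac12\log Df(z)-\frac12\log Df(z').
\]
As $f$ is $C^3$, we have $|S_f(z,z')|\leq C_*|z-z'|^2$ at a definite distance from $0$. For one-sided pairs in a neighbourhood of $U$,
\begin{equation}\label{psi}
S_f(x,x')=\psi(r),\quad S_g(y,y')=\psi(R),\quad\text{where }\psi(r)=\log\frac{\sinh(dr/2)}{d\sinh(r/2)} .
\end{equation}
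The function $\psi$ is smooth and even, with $\psi(0)=0$.

Call an arc $K\subset U$ \emph{regular} if $\dist(K)\geq|K|$. In that case let $w(K)$ be the value of $|r|+|R|$ for the pair of its endpoints.

\begin{lemma}\label{basic}
Let $t=2^{-n}$ and $\Lambda\geq1$, and consider pairs in $U\setminus\{0\}$.
\begin{enumerate}
\item If $|\theta|\leq|\theta'|$, then $e^r$ and $e^R$ lie between $c|\theta/\theta'|^{1/\gamma}$ and $C|\theta/\theta'|^\gamma$.
\item If $|\theta|,|\theta'|\in[t/\Lambda,\Lambda t]$, then $|u-u'|\lesssim\Lambda^\beta\eta_n$.
\item If $K$ is regular, then $w(K)\lesssim(|K|/\dist(K))^\gamma$. If $\theta,\theta'\in K$ and both $|\theta-\theta'|$ and $\dist(K)$ lie in $[t/\Lambda,\Lambda t]$, then $|\log(R/r)|\lesssim\Lambda^\beta\eta_n$.
\item For a family of regular arcs of length $\ell$, with universally bounded overlap and with $\dist(K)\geq\ell'\geq\ell$,
\[
\sum_K w(K)^2\big(\dist(K)/\ell'\big)^{2\beta}\lesssim(\ell/\ell')^\gamma .
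\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (1) and (2), apply \eqref{qs} and \eqref{chain} to the arcs from $0$ to $\theta$ and from $0$ to $\theta'$, inside the smallest symmetric arc containing both. The first part of (3) is \eqref{qs}. For the second, suppose $0<\theta'<\theta$. Since $(e^r-1)/r$ is increasing,
\[
\Big|\log\frac Rr\Big|\leq\Big|\log\frac{e^R-1}{e^r-1}\Big|=|L(\theta',\theta)-L(0,\theta')|,
\]
and \eqref{chain} applies inside $[0,\theta]$. In (4), the arcs with $2^k\ell'\leq\dist(K)<2^{k+1}\ell'$ satisfy $\sum w(K)\lesssim1$ by (1), and $w(K)\lesssim(2^{-k}\ell/\ell')^\gamma$ by (3). Sum over $k\geq0$.
\end{proof}

\section{Reduction of Theorem \ref{decay}}\label{second}

Given an integer $p\geq1$, let $Z_n^\pm=\pm[2^{-n},2^{p-n}]$ and
\[
V_n=\sum_\pm\iint_{Z_n^\pm\times Z_n^\pm}(u-u')^2\,ds\,ds' .
\]
This measures how far $h$ is from being linear on each side of the critical point, at scale $n$. The heart of the article is the following estimate.

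\begin{maintheorem}\label{Ltwo}
For every $p\geq 1$, all large $m$ and all $N\geq m$,
\[
\sum_{n=m}^NV_n\leq C(p)\,(\eta_m^2+\eta_N^2).
\]
\end{maintheorem}

To use it, we carry an arbitrary small arc to the critical point. For four points $\theta_1<\theta_2<\theta_3<\theta_4$ and a symmetric function $F$ of pairs, write $F_{ij}=F(\theta_i,\theta_j)$ and
\[
[F]=F_{13}+F_{24}-F_{12}-F_{34}.
\]
This vanishes if $F=\varphi(\theta)+\varphi(\theta')$, and $[L]$ is the logarithm of a cross-ratio distortion of $h$.

\begin{lemma}\label{spread}
For every $\delta>0$ there is $p=p(\delta)$ such that $\eps_n\leq\delta\eta_n+C(\delta)V_n^{1/2}$ for large $n$.
\end{lemma}

\begin{proof}
Let $t=2^{-n}$. In the definition of $\eps_n$ we may assume, at the cost of a factor $2$, that the arcs share an endpoint. Say $J'=[\theta_1,\theta_2]$ and $J=[\theta_1,\theta_3]$; the other case is symmetric. Let $\Lambda$ be large, $\theta_4=\theta_1+\Lambda t$ and $K=[\theta_1,\theta_4]$. Let $p$ be the least integer with $2^p\geq2\Lambda^2$.

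\emph{From ratios to cross-ratios.} Put $X=(x_3-x_2)/(x_4-x_3)$ and $Y=(y_3-y_2)/(y_4-y_3)$, and write $\theta_3-\theta_2=t/\Lambda'$ with $\Lambda'\geq1$. By \eqref{qs} and \eqref{chain},
\[
|L_{24}-L_{34}|=\Big|\log\frac{1+Y}{1+X}\Big|\leq\max(X,Y)\,|L_{23}-L_{34}|\lesssim(\Lambda\Lambda')^{\beta-\gamma}\eta_n .
\]
Hence $|L(J)-L(J')|\leq|[L]|+C\Lambda^{\beta-\gamma}\eta_n$.

\emph{Transport.} Let $K_i=K+i\rho$, and let $\Gamma_i$ be the value of $[L]$ at the four points translated by $i\rho$. Let $i_-<0\leq i_+$ be consecutive times at which $\dist(K_i)\leq\Lambda^2t$. By \eqref{arith} we have $i_+-i_-\lesssim1/(\Lambda^2t)$. By \eqref{arith} again, if $\Lambda$ is large then the left endpoints of $K_{i_-},\dots,K_{i_+}$ are more than $3\Lambda t$ apart. So these arcs are disjoint, and one of $K_{i_-}$, $K_{i_+}$ is at distance at least $\Lambda t$ from $0$. That arc lies in $Z=Z_n^+$ or in $Z=Z_n^-$.

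For $i_-<i<i_+$ we have $\Gamma_{i+1}-\Gamma_i=[S_g(y,y')-S_f(x,x')]$, evaluated in $K_i$. The arcs $K_i\not\subset U$ contribute a total of at most
\[
C_*\sum\big(|x(K_i)|^2+|y(K_i)|^2\big)\leq C_*(\Lambda t)^\gamma,
\]
which is less than $\Lambda^{-\gamma}\eta_n$ for large $n$. If $K_i\subset U$, then $K_i$ is regular. Each of the four pairs involved is at least $t/4$ apart, so by Lemma \ref{basic}(3)
\[
|\psi(R)-\psi(r)|\lesssim w(K_i)^2\,|\log(R/r)|\lesssim w(K_i)^2\big(\dist(K_i)/t\big)^\beta\eta_n .
\]
By Lemma \ref{basic}(4), with $\ell=\Lambda t$ and $\ell'=\Lambda^2t$, we conclude that $[L]=\Gamma_0$ is within $C\Lambda^{2\beta-\gamma}\eta_n$ of both $\Gamma_{i_+}$ and $\Gamma_{i_-+1}$.

One of these two numbers is $[L]$ or $[\wt L]$ evaluated in $Z$. By \eqref{La} it equals $[\Psi_a(R)-\Psi_a(r)]$, with $a=1/2$ or $a=d/2$. Here $|r|,|R|\geq c(\Lambda)$ by \eqref{qs}, so its absolute value is at most $C(\Lambda)\osc_Zu$. Altogether,
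\[
\eps_n\leq C\Lambda^{2\beta-\gamma}\eta_n+C(\Lambda)\osc_Zu .
\]

\emph{Averaging.} If $\theta,\theta'\in Z$ and $|\theta-\theta'|\leq t/\Lambda_1\leq t$, Lemma \ref{basic}(3) gives
\[
|u-u'|\leq(|r|+|R|)\,|\log(R/r)|\leq C(\Lambda)\Lambda_1^{\beta-\gamma}\eta_n .
\]
Any two points of $Z$ lie in subarcs of $Z$ of length $t/\Lambda_1$, and these have $ds$-measure at least $c(\Lambda,\Lambda_1)$. Averaging $|u-u'|$ over the product of the two subarcs, we get
\[
\osc_Zu\leq C(\Lambda)\Lambda_1^{\beta-\gamma}\eta_n+C(\Lambda,\Lambda_1)V_n^{1/2}.
\]
Now choose $\Lambda$ large, and then $\Lambda_1$ large.
\end{proof}

\begin{proof}[Proof that Theorem \ref{Ltwo} implies Theorem \ref{decay}]
For $m\leq n\leq N$, the definition of $\eta_n$ gives
\[
\eta_n^2\leq2^{-2\beta(n-m)}\eta_m^2+2^{-2\beta(N-n)}\eta_N^2+\sum_{j=m}^N2^{-2\beta|n-j|}\eps_j^2 .
\]
Summing, and using Lemma \ref{spread} and Theorem \ref{Ltwo}, we get for large $m$
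\[
\sum_{n=m}^N\eta_n^2\leq C\Big(\eta_m^2+\eta_N^2+\sum_{n=m}^N\eps_n^2\Big)\leq C(\delta)(\eta_m^2+\eta_N^2)+2C\delta^2\sum_{n=m}^N\eta_n^2 .
\]
Fix a universal $\delta$ with $2C\delta^2\leq1/2$. Then $\sum_{n=m}^N\eta_n^2\leq C_1(\eta_m^2+\eta_N^2)$ with $C_1>1$ universal. Since $\eta_N$ is bounded, the series converges, and so $\eta_N\to0$. Therefore $\sum_{n\geq m}\eta_n^2\leq C_1\eta_m^2$, that is,
\[
\sum_{n\geq m+1}\eta_n^2\leq(1-1/C_1)\sum_{n\geq m}\eta_n^2\qquad\text{for all large }m.
\]
As $\eps_n\leq\eta_n$, the theorem follows.
\end{proof}

\section{The energy}\label{energy}

\subsection{Definition}
Given $\tau\in\T$, let $\mathcal D_n$ be the partition of $\T$ by the points of $\tau+2^{-n}\Z$. For an atom $I=[\theta_2,\theta_3]$, let $\wh I=[\theta_1,\theta_4]$ be its union with its two neighbours. The sets $\Delta_n=\bigcup_{I\in\mathcal D_n}I\times\wh I$ are symmetric and decreasing. Consider the measures
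\[
\omega=\frac{dx\,dx'}{(x-x')^2},\qquad\qquad \nu_n=\Big(\frac1{x-x_1}+\frac1{x_4-x}\Big)dx\quad\text{on each }I\in\mathcal D_n,
\]
where $x_i=x(\theta_i)$. For a symmetric function $F$ of pairs put
\[
\Phi_I(F)=\int_I\big(F(\theta_1,\theta)+F(\theta,\theta_4)-F(\theta_1,\theta_4)\big)\,d\nu_n(\theta)+\frac12[F],
\]
and $\Phi_n=\sum_{I\in\mathcal D_n}\Phi_I$. For large $m<N$ let $\Omega=\Delta_m\setminus\Delta_N$ and define
\[
E_\tau(F)=\iint_\Omega F\,d\omega+\Phi_m(F)-\Phi_N(F).
\]
This is the integral of $F$ against a finite signed measure carried by pairs at least $2^{-N}$ apart. The number $E_\tau(L)$ is the \emph{energy} of $h$ between the scales $m$ and $N$. The terms $\Phi_n$ are chosen so that it has no linear part:

\begin{lemma}\label{null}
If $\varphi$ and $v$ are bounded Borel functions on $\T$, then $E_\tau$ vanishes on $\varphi+\varphi'$ and on $(v-v')/(x-x')$.
\end{lemma}

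\begin{proof}
Integrating in $x'$, we see that both marginals of $\omega|_\Omega$ are $\nu_N-\nu_m$. Since $\Phi_n(\varphi+\varphi')=2\int\varphi\,d\nu_n$, the first claim follows.

For $F=(v-v')/(x-x')$, the number $E_\tau(F)$ is the integral of $v$ against a finite signed measure. So we may assume that $v=X(x)$ with $X$ smooth. Replace $x$ by $x+\epsilon X(x)$, and denote by a dot the derivative at $\epsilon=0$. The derivative of $\log|x-x'|$ is $F$. Hence
\begin{gather*}
\dot\omega=\big(DX(x)+DX(x')-2F\big)\,\omega,\\
\dot\nu_n=\big(DX(x)-F(\theta_1,\theta)-F(\theta,\theta_4)+F(\theta_1,\theta_4)\big)\,\nu_n .
\end{gather*}
Also $\nu_n(I)=[\log|x-x'|]$, so $\dot\nu_n(I)=[F]$. The last two identities give
\[
\Phi_n(F)=\int DX(x)\,d\nu_n-\tfrac12\dot\nu_n(\T).
\]
Differentiating $\omega(\Omega)=\nu_N(\T)-\nu_m(\T)$, we obtain
\[
2\int DX(x)\,d(\nu_N-\nu_m)-2\iint_\Omega F\,d\omega=\dot\nu_N(\T)-\dot\nu_m(\T).
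\]
This says that $\iint_\Omega F\,d\omega=\Phi_N(F)-\Phi_m(F)$.
\end{proof}

\subsection{One step of the dynamics}
Define $\wt\omega$, $\wt\nu_n$, $\wt\Phi_I$ and $\wt E_\tau$ with the same partitions, but with $\wt x$ in place of $x$. Lemma \ref{null} holds for them too, and a change of variables gives $\wt E_\tau(\wt L)=E_{\tau+\rho}(L)$. The function $\tau\mapsto E_\tau(L)$ is continuous on $\T$. We choose $\tau$ where it is maximal, so that
\begin{equation}\label{max}
\wt E_\tau(\wt L)\leq E_\tau(L).
\end{equation}

We now subtract the linear parts. Define bounded functions $v$ and $\varphi$ by
\[
v=xu,\quad\varphi=0\quad\text{on }U,\qquad\qquad v=0,\quad\varphi=\frac12\log\frac{Dg(y)}{Df(x)}\quad\text{off }U,
\]
with $v(0)=0$, and put
\[
B=L-\frac{v-v'}{x-x'},\qquad\wt B=\wt L-\frac{Df(x)v-Df(x')v'}{\wt x-\wt x'}-\varphi-\varphi' .
\]
(Here $\wt B$ is not a translate of $B$.) Direct computation gives two formulas. First, on arcs that avoid $0$,
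\begin{equation}\label{diff}
\wt B-B=S_g(y,y')-S_f(x,x')-(v\,\partial_1+v'\partial_2)S_f(x,x').
\end{equation}
This uses the identity $2\varphi=\log Dg(y)-\log Df(x)-v\,D^2f(x)/Df(x)$, whose right side is $(d-1)u-(d-1)u=0$ on $U\setminus\{0\}$. Second, on $U\times U$ the subtracted terms are $a(u+u')+D\Psi_a(r)(R-r)$. So by \eqref{La}
\begin{equation}\label{taylor}
\int_r^R(R-\xi)\,D^2\Psi_a(\xi)\,d\xi\quad\text{equals $B$ for $a=\tfrac12$, and equals $\wt B$ for $a=\tfrac d2$.}
\end{equation}
If one point of a pair in $U\times U$ is $0$, then $B=\wt B=0$. Note that $D^2\Psi_a=-k_a$ for one-sided pairs and $D^2\Psi_a=\kappa_a$ for two-sided pairs, where
\[
k_a(r)=\frac{a^2}{\sinh^2ar}\leq\frac1{r^2},\qquad\kappa_a(r)=\frac{a^2}{\cosh^2ar}.
\]

Let $\mu=\wt B\,\wt\omega-B\,\omega$, a signed measure on compact sets of pairs off the diagonal. By Lemma \ref{null} we may replace $L$ and $\wt L$ by $B$ and $\wt B$ in \eqref{max}. This gives
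\begin{equation}\label{balance}
\mu(\Omega)\leq\sum_{I\in\mathcal D_m\cup\mathcal D_N}\big|\wt\Phi_I(\wt B)-\Phi_I(B)\big| .
\end{equation}

\begin{prop}\label{balanceprop}
For large $m$ and all $N>m$ we have $\mu\big(\Omega\cap(U\times U)\big)\lesssim\eta_m^2+\eta_N^2$.
\end{prop}

\begin{proof}
Let $n\geq m$, $t=2^{-n}$ and $I\in\mathcal D_n$. By \eqref{qs}, $\nu_n(I)$ and $\wt\nu_n(I)$ are universally bounded. If $\wh I$ is regular or is not contained in $U$, put
\[
\err(I)=\sup|\wt B-B|+\sup|S_f(x,x')|\cdot\sup|B|,
\]
the suprema being over pairs in $\wh I$ at least $t/2$ apart. On such arcs $|S_f|\lesssim1$, and
\[
\wt\omega=e^{-2S_f(x,x')}\omega,\qquad\wt\nu_n=e^{S_f(x_1,x_4)-S_f(x_1,x)-S_f(x,x_4)}\nu_n .
\]
Pairs outside $\Delta_{n+1}$ are at least $t/2$ apart, so $(I\times\wh I)\setminus\Delta_{n+1}$ has universally bounded measure for $\omega$ and $\wt\omega$. It follows that
\begin{equation}\label{err}
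\big|\wt\Phi_I(\wt B)-\Phi_I(B)\big|+|\mu|\big((I\times\wh I)\setminus\Delta_{n+1}\big)\lesssim\err(I).
\end{equation}
We distinguish three kinds of atoms.

\emph{Atoms with $\wh I\not\subset U$.} On the pairs considered, $|L|\leq C_*n$ by \eqref{qs}. If $\wh I$ misses $U$, then $v=0$ there, and \eqref{diff} gives $\err(I)\leq C_*n(|x(\wh I)|^2+|y(\wh I)|^2)$. Boundedly many $\wh I$ contain an endpoint of $U$. For these, $|\partial_iS_f|\leq C_*|x(\wh I)|$ by \eqref{psi}, and $|B|\leq C_*(n+|x(\wh I)|^{-1})$. Hence $\err(I)\leq C_*(|x(\wh I)|+|y(\wh I)|)$. So the sum of $\err(I)$ over the atoms of this kind is at most $C_*n2^{-\gamma n}$. Summing over \emph{all} $n\geq m$, we get at most $2^{-2\beta m}\leq\eta_m^2$ for large $m$. By \eqref{err}, this bounds both the contribution of these atoms to \eqref{balance} and the total variation of $\mu$ on $\Omega\setminus(U\times U)$.

It remains to show that the other atoms of $\mathcal D_n$ contribute at most $C\eta_n^2$ to \eqref{balance}.

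\emph{Atoms with $\wh I$ regular.} Let $z=\log(R/r)$. By Lemma \ref{basic}(3), $|z|\lesssim(\dist(\wh I)/t)^\beta\eta_n$ on the pairs considered. Since $k_{1/2}-k_{d/2}$ is bounded and $k_{1/2}(\xi)\leq\xi^{-2}$, formula \eqref{taylor} gives
\[
|\wt B-B|\lesssim(R-r)^2\leq w(\wh I)^2z^2,\qquad|B|\leq e^z-1-z\leq(1+R/r)\,z^2 .
\]
The values of $|r|$ on these pairs are comparable to each other, by \eqref{qs}. So $\sup|S_f|\lesssim r^2$ for each of them, by \eqref{psi}. Therefore
\[
\err(I)\lesssim w(\wh I)^2\big(\dist(\wh I)/t\big)^{2\beta}\eta_n^2,
\]
and the sum over $I$ is at most $C\eta_n^2$ by Lemma \ref{basic}(4).

\emph{The remaining atoms.} There are boundedly many, and $\wh I\subset[-6t,6t]$. It suffices to show that $|B|+|\wt B|\lesssim\eta_n^2$ for pairs in $[-6t,6t]$ at least $t$ apart. We may assume $0<|\theta|\leq|\theta'|$, so that $|\theta'|\asymp t$. If the pair is one-sided, then $r,R\leq-c$ by \eqref{qs}. In either case, for $\xi$ between $r$ and $R$ and $a\in\{1/2,d/2\}$, Lemma \ref{basic}(1) gives $|D^2\Psi_a(\xi)|\lesssim e^\xi\lesssim(|\theta|/t)^\gamma$. By Lemma \ref{basic}(2), $(R-r)^2\lesssim(t/|\theta|)^{2\beta}\eta_n^2$. Now apply \eqref{taylor}.
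\end{proof}

\section{Power maps increase the energy}\label{power}

On $U\times U$ we have $\omega=|D^2\Psi_{1/2}(r)|\,ds\,ds'$ and $\wt\omega=|D^2\Psi_{d/2}(r)|\,ds\,ds'$. By \eqref{taylor}, the density of $\mu$ with respect to $ds\,ds'$ is therefore $G(r,R)$ on one-sided pairs and $H(r,R)$ on two-sided pairs, where
\begin{align*}
G(r,R)&=\int_r^R(R-\xi)\big(k_{1/2}(r)k_{1/2}(\xi)-k_{d/2}(r)k_{d/2}(\xi)\big)\,d\xi\qquad(rR>0),\\
H(r,R)&=\int_r^R(R-\xi)\big(\kappa_{d/2}(r)\kappa_{d/2}(\xi)-\kappa_{1/2}(r)\kappa_{1/2}(\xi)\big)\,d\xi .
\end{align*}
The function $H$ changes sign. The next two lemmas show that $G$ makes up for this.

\begin{lemma}\label{pointwise}
There is a universal $r_0>0$ such that:
\begin{enumerate}
\item $G\geq0$ and $|H|\lesssim e^{-|r|}(R-r)^2$;
\item $H\geq c\,(R-r)^2$ if $|r|,|R|\leq r_0$;
\item $G+H\geq c(\Lambda)(R-r)^2$ if $rR>0$ and $|r|,|R|\leq\Lambda$.
\end{enumerate}
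\end{lemma}

\begin{proof}
In both integrals $(R-\xi)\,d\xi$ is a positive measure of mass $(R-r)^2/2$, so it suffices to look at the second factors. Item (1) holds because $k_a$ decreases with $a$, and $\kappa_a(r)\lesssim e^{-|r|}$ for $a\in\{1/2,d/2\}$. Item (2) holds because $\kappa_{d/2}(0)>\kappa_{1/2}(0)$. For (3), put $T_a=\tanh^2(ar)\tanh^2(a\xi)$, so that $\kappa_a(r)\kappa_a(\xi)=T_a\,k_a(r)k_a(\xi)$. The factor to be estimated is
\[
(1-T_{1/2})\,k_{1/2}(r)k_{1/2}(\xi)-(1-T_{d/2})\,k_{d/2}(r)k_{d/2}(\xi).
\]
Since $k_{1/2}\geq k_{d/2}$, it is at least
\[
(T_{d/2}-T_{1/2})\,k_{d/2}(r)k_{d/2}(\xi)=\big(1-T_{1/2}/T_{d/2}\big)\,\kappa_{d/2}(r)\kappa_{d/2}(\xi).
\]
This extends to a continuous positive function of $(r,\xi)\in\R^2$.
\end{proof}

\begin{lemma}\label{fourier}
Let $W\subset U$ be the preimage under $x$ of a symmetric set $\{e^{s_1}\leq|z|\leq e^{s_2}\}$. The integral of $H\,ds\,ds'$ over the two-sided pairs of $W\times W$ is at least its integral over the one-sided pairs of $W\times W$.
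\end{lemma}

\begin{proof}
Parametrize both components of $W$ by $s\in[s_1,s_2]$, and let $Y_\pm(s)$ be the values of $\log|y|$ on them. For signs $i,j\in\{\pm1\}$ put $R_{ij}=Y_i(s)-Y_j(s')$. We must show that $-\sum_{i,j}ij\iint H(r,R_{ij})\,ds\,ds'\geq0$, where $r=s-s'$. By Taylor's formula, $H(r,R)$ is the increment, from $a=1/2$ to $a=d/2$, of
\[
\kappa_a(r)\big(\log\cosh aR-\log\cosh ar-a(R-r)\tanh ar\big).
\]
Terms that do not depend on $i$, or do not depend on $j$, cancel in the signed sum. So it suffices to prove that
\[
Q(a)=-\sum_{i,j}ij\iint\kappa_a(r)\log\cosh(aR_{ij})\,ds\,ds'
\]
is nondecreasing in $a$. The Fourier transform of $\cosh^{-2}$ is $\pi\xi/\sinh(\pi\xi/2)$. Hence, with
\[
\wh\kappa_a(\xi)=\frac{\xi}{2\sinh(\pi\xi/2a)}>0,
\]
we have
\[
\kappa_a(r)=\int_\R\wh\kappa_a(\xi)\cos(\xi r)\,d\xi,\qquad\log\cosh aR=\int_\R\wh\kappa_a(\zeta)\,\frac{1-\cos\zeta R}{\zeta^2}\,d\zeta ,
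\]
the second formula being the first integrated twice. Substitute these in $Q(a)$. The term $1$ cancels in the signed sum, and since $\wh\kappa_a$ is even we are left with
\[
Q(a)=\iint_{\R^2}\frac{\wh\kappa_a(\xi)\,\wh\kappa_a(\zeta)}{\zeta^2}\,\bigg|\int_{s_1}^{s_2}e^{\sqrt{-1}\,\xi s}\Big(e^{\sqrt{-1}\,\zeta Y_+(s)}-e^{\sqrt{-1}\,\zeta Y_-(s)}\Big)ds\bigg|^2d\xi\,d\zeta .
\]
Finally, $\wh\kappa_a(\xi)$ increases with $a$ for every $\xi$.
\end{proof}

\section{Proof of Theorem \ref{Ltwo}}\label{final}

Fix $p$, a large $m$, and $N\geq m$. Let $W$ be the smallest set of the form considered in Lemma \ref{fourier} that contains $\pm[2^{-N},2^{p-m}]$. By Lemma \ref{basic}(1), $2^{-N}\lesssim|\theta|\lesssim2^{p-m}$ on $W$. We apply Section \ref{energy} to the scales $m'=m-p'$ and $N'=N+p'$, so that now $\Omega=\Delta_{m'}\setminus\Delta_{N'}$. By Lemma \ref{basic}(3) we can choose $p'=p'(p)$ so large that:
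\begin{itemize}
\item $W\times W\subset\Delta_{m'}$;
\item every pair in $(W\times W)\cap\Delta_{N'}$ is one-sided and has $|r|,|R|\leq r_0$.
\end{itemize}
Proposition \ref{balanceprop} gives
\begin{equation}\label{upper}
\mu\big(\Omega\cap(U\times U)\big)\lesssim\eta_{m'}^2+\eta_{N'}^2\leq C(p)(\eta_m^2+\eta_N^2).
\end{equation}
We bound the left side from below by splitting $\Omega\cap(U\times U)$ into three parts.

\emph{Pairs in $W\times W$.} All two-sided pairs of $W\times W$ belong to $\Omega$. So by Lemma \ref{fourier},
\[
\mu\big(\Omega\cap(W\times W)\big)\geq\iint_{\text{one-sided pairs of }W\times W}(H+\mathbf 1_\Omega\,G)\,ds\,ds' .
\]
By Lemma \ref{pointwise}(3) on $\Omega$ and Lemma \ref{pointwise}(2) off $\Omega$, the integrand is nonnegative. For the same reason it is at least $c(p)(u-u')^2$ on $Z_n^\pm\times Z_n^\pm$ for $m\leq n\leq N$, since there $|r|,|R|\leq C(p)$. A pair belongs to at most $p+1$ of these squares. Hence
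\[
\mu\big(\Omega\cap(W\times W)\big)\geq c(p)\sum_{n=m}^NV_n .
\]

\emph{Other one-sided pairs.} Their contribution is nonnegative, because $G\geq0$.

\emph{Other two-sided pairs.} Say $|\theta|\leq|\theta'|$. Since the pair lies in $\Omega$, we have $2^{-N'}\leq|\theta|+|\theta'|\leq2^{1-m'}$. Since it does not lie in $W\times W$, either $|\theta|<2^{-N}$ or $|\theta'|>2^{p-m}$. So, for $n=N$ or $n=m$,
\[
|\theta|\leq C(p)2^{-n}\qquad\text{and}\qquad|\theta'|\geq c(p)2^{-n}.
\]
Split these pairs into the dyadic blocks $|\theta|\asymp2^{-n-i}$, $|\theta'|\asymp2^{-n+j}$, with integers $i,j\geq-C(p)$. Each block has universally bounded measure for $ds\,ds'$. On it, Lemma \ref{pointwise}(1) and Lemma \ref{basic}(1),(2) give
\[
|H|\lesssim e^{-|r|}(u-u')^2\leq C(p)\,2^{(2\beta-\gamma)(i+j)}\eta_n^2 .
\]
Summing over $i$ and $j$, the total variation of $\mu$ on this part is at most $C(p)(\eta_m^2+\eta_N^2)$.

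These three estimates and \eqref{upper} prove Theorem \ref{Ltwo}, and with it Theorems \ref{decay} and \ref{main}.\qed

\section{Concluding remarks}

Apart from Theorem \ref{rb}, the proof uses only that $d>1$ and that the maps are $C^3$ away from the critical point. It therefore applies to power-law singularities with $1<d<3$ whenever the conclusion of Theorem \ref{rb} holds.

Bounded type enters through \eqref{arith} and \eqref{qs}. Both fail for unbounded type, so we do not recover the $C^1$ rigidity of \cite{KT07,GMdM}. It would be interesting to know whether the energy, taken over dynamical partitions instead of dyadic ones, can handle that case, or the case of several critical points.

\appendix

\section{The exponent must depend on the type}\label{app}

The failure of $C^{1+\alpha}$ rigidity for some unbounded types was discovered in \cite[Section 5]{dFdM1}. The following variant shows that the quantifiers in Theorem \ref{main} cannot be improved.

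\begin{prop}
Fix $d\geq3$ and $\alpha\in(0,1)$. For all large $M$ there are two $C^3$ critical circle maps of criticality $d$ and rotation number $\rho=[M,M,\dots]$ that are not $C^{1+\alpha}$ conjugate.
\end{prop}

\begin{proof}
Take such a map $f$, normalized as in Section \ref{first}, and a small closed arc around $f(0)$ that misses $0$. Let $\mathcal G$ be the set of maps $\phi\circ f$ with rotation number $\rho$, where $\phi$ is a $C^3$ diffeomorphism equal to the identity on that arc. With the $C^3$ topology on $\phi$, this is a Baire space. Suppose that every $g\in\mathcal G$ is $C^{1+\alpha}$ conjugate to $f$.

For $n\geq2$ choose $j=j(n)\in[1,q_n)$ with $|f^j(I_n)|\leq1/(q_n-1)\leq2M^{-n}$, and put
\[
A_n(g)=\log Dg^{q_n}\big(g^j(0)\big).
\]
If $h$ is a smooth conjugacy from $f$ to $g$, it fixes $0$, and $A_n(g)-A_n(f)$ is the increment of $\log|Dh|$ across $f^j(I_n)$. So this difference is $O(M^{-\alpha n})$. Each $A_n$ is continuous. By Baire's theorem there are a nonempty open set $\mathcal O\subset\mathcal G$ and a constant $C_*$ such that
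\begin{equation}\label{baire}
|A_n(\wh g)-A_n(g)|\leq C_*M^{-\alpha n}\qquad\text{for all }g,\wh g\in\mathcal O\text{ and }n\geq2.
\end{equation}

Fix $g\in\mathcal O$, with conjugacy $y$ from the rotation. Below, $O(\cdot)$ is uniform in $n$. Let $J_i$ be the image under $y$ of the arc of radius $c/q_n$ centred at $i\rho$, where $c$ is so small that $J_0,\dots,J_{2q_n}$ are disjoint. By Theorem \ref{rb} and \eqref{qs}, the points $0$ and $z_n=g^{q_n}(0)$ divide $J_0$ and $J_{q_n}$, respectively, into pieces of length at least $K_0^{-n}/C_*$. Near $0$ we have $D^2g/Dg=(d-1)/z$. So, outside $J_0$, the function $|D^2g/Dg|$ is $O(K_0^n)$ and has integral at most $2(d-1)n\log K_0+O(1)$. Hence, on $J_{q_n}$ and for $k\leq q_n$,
\[
Dg^k=O\big(K_0^{2(d-1)n}\big)\,|J_{q_n+k}|/|J_{q_n}| .
\]
The chain rule then gives $|D\log Dg^j|=O(K_0^{2dn})$ on $J_{q_n}$.

Let $\ell=(2K_0^{2d})^{-n}$. Let $\chi\geq0$ be smooth, supported in $[-1,1]$ and equal to $1$ near $0$. For $|\tau|\leq1$ put
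\[
\wh g=(\mathrm{id}+b)\circ g,\qquad b(z_n+\ell\xi)=\ell^4\chi(\xi)(\xi+\tau),
\]
with $b=0$ elsewhere. Since $b\geq0$ for $\tau=1$ and $b\leq0$ for $\tau=-1$, some $\tau$ gives rotation number $\rho$. For large $n$ the function $b$ is supported in $J_{q_n}$ and has $C^3$ norm $O(\ell)$, so $\wh g\in\mathcal O$. Up to time $2q_n$ the critical orbit meets the support of $b$ only at time $q_n$. Therefore
\[
A_n(\wh g)-A_n(g)=\log(1+\ell^3)+\log\frac{Dg^j(z_n+\tau\ell^4)}{Dg^j(z_n)}=\ell^3\big(1+O(2^{-n})\big).
\]
By \eqref{baire} this forces $M^\alpha\leq8K_0^{6d}$. Since $K_0$ depends only on $d$, that is false for large $M$.
\end{proof}

\end{document}
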